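\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\mathsf{D}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\title{Existence of densities for the three-dimensional\\ Navier--Stokes equations with degenerate noise}
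\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\textbf{Abstract:}
Let $u$ be a Leray--Hopf solution of the Navier--Stokes equations on the three-dimensional torus, driven by a finite-dimensional noise that satisfies a H\"ormander condition. It is enough to force the Fourier modes with $|k|=1$. We prove that every finite-dimensional projection of $u(t)$ has a density. This holds for all $t$ if $u$ is stationary, and in general for all $t$ outside a deterministic set of zero $\frac12$-dimensional Hausdorff measure. The stationary densities belong to a Besov space of positive order. The noise may be multiplicative with a H\"older continuous coefficient, and the solution is never differentiated with respect to it.
\end{quote}

\section{Introduction}

A viscous fluid stirred at large scales is commonly modelled by the Navier--Stokes equations with a random force acting on a few Fourier modes. All other modes receive their randomness through the nonlinear term. One expects this transfer to be complete, in the sense that any finite collection of modes has a joint density. In two dimensions this is a theorem of Mattingly and Pardoux \cite{MP06}. Our subject is the three-dimensional problem, where one has to work with weak solutions.

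We first fix the setting. Let $H=H^0$ be the space of square integrable, real, divergence-free vector fields of mean zero on $\mathbb{T}^3=\R^3/(2\pi\Z)^3$, with scalar product $(\cdot,\cdot)$. Let $\Pi$ be the orthogonal projection onto $H$, $A=-\Delta$ and $B(u,v)=\Pi(u\cdot\nabla v)$. We write $H^k$ for the corresponding Sobolev spaces, $\|u\|_k=\|A^{k/2}u\|_{L^2}$ and $H^\infty=\bigcap_kH^k$. Given $\nu>0$ and $f,g_1,\dots,g_m\in H^\infty$, consider
\begin{align}\label{NS}
 du+\big(\nu Au+B(u,u)\big)dt=f\,dt+\sum_{j=1}^m g_j\,dZ_j(t).
\end{align}
Here $Z$ is a continuous adapted process in $\R^m$ with $Z(0)=0$, on a stochastic basis $(\Omega,\F,(\F_t)_{t\geq0},\P)$ with the usual conditions. The main case is that of a Brownian motion. Put $w=\sum_jg_jZ_j$. An adapted process $u$ with weakly continuous paths in $H$ is a \emph{Leray--Hopf solution} if it has the following properties.
\begin{enumerate}
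\item[(i)] $\E\big[\sup_{t\leq T}\|u(t)\|_0^2+\int_0^T\|u(t)\|_1^2dt\big]<\infty$ for all $T>0$.
\item[(ii)] Almost surely, the time-integrated form of \eqref{NS} holds when tested against elements of $H^\infty$.
\item[(iii)] For Lebesgue almost every $s>0$, the process $v=u-w$ satisfies, almost surely for all $t\geq s$,
\begin{align}\label{ENERGY}
 \frac12\|v(t)\|_0^2+\nu\int_s^t\|v\|_1^2dr\leq\frac12\|v(s)\|_0^2+\int_s^t\big(f-\nu Aw-B(u,w),v\big)dr.
\end{align}
\end{enumerate}
A time $s$ for which the assertion in (iii) holds is called \emph{admissible}. We call $u$ \emph{stationary} if the law of $u(t)$ does not depend on $t$. Condition (iii) is the usual energy inequality, written in a variable that removes the It\^o terms. For Brownian noise, limits of Galerkin approximations provide such solutions for every initial value in $H$, as well as stationary ones, see \cite{FG95,FR02}. We assume neither uniqueness nor a Markov property, and it does not matter how the solution was constructed.

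The two-dimensional results \cite{MP06,AKSS07}, and their extensions to semilinear equations \cite{HM11,GH19}, differentiate the solution with respect to the noise. This is not available for weak solutions in three dimensions. Debussche and Romito \cite{DR14} obtained densities in two situations. The first concerns Markov solutions when all but finitely many modes are forced. The second concerns projections of Galerkin limits onto modes that are forced directly; there the density has Besov regularity. Romito then proved H\"older continuity and time regularity of these densities \cite{R16a,R16b}, and a principle that transfers absolute continuity from local smooth solutions to weak ones \cite{R14}. None of these works reaches an unforced mode when the noise is finite-dimensional. Under a non-degeneracy assumption, Shirikyan \cite{S07} showed that the projections of stationary measures dominate a measure with almost everywhere positive density, which does not exclude a singular part. To our knowledge, absolute continuity in the hypoelliptic case has remained open, even for stationary solutions. We settle the problem for stationary solutions. For arbitrary Leray--Hopf solutions we settle it at every time that is almost surely not a blow-up time, and this leaves out a set of times of zero $\frac12$-dimensional Hausdorff measure.

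Our starting point is the method that Friesen, Jin and R\"udiger \cite{FJR18} applied to branching processes with immigration, and that goes back to \cite{FP10,DF13,DR14}. One freezes the coefficients on a short interval $[t-\e,t]$, moves a finite difference onto the law of the frozen noise, and balances the resulting loss against the error of freezing. In \cite{FJR18} each direction is smoothed on its own scale, and a weight removes the region where the smoothing degenerates. We use both features. A single Euler step sees only the forced modes, so we freeze the coefficients of a stochastic Taylor polynomial of high order instead. This polynomial is a linear function of the iterated integrals of the noise, which form an element of a nilpotent group. A small right translation in that group hardly changes their law, and it moves the polynomial in the direction of a prescribed Lie bracket. The lifting to a nilpotent group is a classical device of Rothschild and Stein \cite{RS76}; for stochastic Taylor series see \cite{BA89}. For brackets of first order, Bally and Caramellino \cite{BC17} combined a Taylor expansion with Malliavin calculus to obtain densities of Wiener functionals.

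\section{Statement of the results}

\subsection{Observables and the Besov space}

A \emph{polynomial on $H^k$} is a map $\Phi:H^k\to\R^d$ of the form $\Phi(v)=\sum_{n=0}^{n_0}\Phi_n(v,\dots,v)$, where $k\geq0$ is an integer and each $\Phi_n$ is continuous and $n$-linear. Fourier coefficients, point values and the energy are examples. For $h\in\R^d$ write $\Delta_h\phi=\phi(\cdot+h)-\phi$. For $\lambda\in(0,1)$, the Besov space $B^\lambda_{1,\infty}(\R^d)$ consists of the functions $\phi$ with
\[
 \|\phi\|_{B^\lambda_{1,\infty}}=\|\phi\|_{L^1}+\sup_{0<|h|\leq1}|h|^{-\lambda}\|\Delta_h\phi\|_{L^1}<\infty.
\]
It is contained in $L^p(\R^d)$ for $1\leq p<d/(d-\lambda)$.

\subsection{Conditions on the noise}

The following condition is in force throughout the paper.
\begin{enumerate}
\item[(A)] One has $Z(t)=\int_0^t\beta(r)dr+\int_0^t\sigma(r)dW(r)$, where $W$ is an $m$-dimensional $(\F_t)$-Brownian motion. The processes $\beta$ and $\sigma$ are progressively measurable, $\sigma$ is an invertible $m\times m$ matrix, and $\beta,\sigma,\sigma^{-1}$ are bounded by a constant. There is $\theta\in(0,1]$ such that, for each $T>0$,
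\[
 \E\big[|\sigma(t)-\sigma(s)|^2\big]\leq C_T|t-s|^{2\theta},\qquad s,t\in[0,T].
\]
\end{enumerate}
The directions reached through the nonlinearity are described by
\[
 \A_0=\operatorname{span}\{g_1,\dots,g_m\},\qquad \A_{n+1}=\A_n+\operatorname{span}\{B(a,b)+B(b,a)\ |\ a,b\in\A_n\},
\]
and $\A=\bigcup_n\A_n$. The H\"ormander condition for \eqref{NS} reads as follows.
\begin{enumerate}
\item[(H)] The space $\A$ is dense in $H^k$ for every $k$.
\end{enumerate}

\begin{Example}\label{EX}
(a) A Brownian motion satisfies (A).

(b) Let $\beta=0$ and $\sigma(t)=G(u(t))$, where $G$ and $G^{-1}$ are bounded and $G$ is H\"older continuous of any order $\vartheta\in(0,1]$ for the norm of $H^{-3}$. By (ii),
\[
 \|u(t)-u(s)\|_{-3}\leq C\Big(1+\sup_{r\leq T}\|u(r)\|_0^2\Big)|t-s|+C|Z(t)-Z(s)|.
\]
Together with (i), this gives (A) with $\theta=\vartheta/4$.

(c) Let $\cK=-\cK$ be a finite subset of $\Z^3\setminus\{0\}$, and let $H_\cK$ be the space of fields in $H$ with Fourier support in $\cK$. If $\cK$ generates the group $\Z^3$ and $\A_0\supset H_\cK$, then (H) holds, see Lemma \ref{LEM:H}. The choice $\cK=\{|k|=1\}$ requires $m=12$.
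\end{Example}

\subsection{Existence of densities for Leray--Hopf solutions}

For $t>0$, the event that $t$ is a regular time is
\[
 \mathcal{R}_t=\Big\{\sup_{r\in[t-\e,t]}\|u(r)\|_1<\infty\ \text{ for some }\e\in(0,t)\Big\}.
\]
On this event $u(t)\in H^\infty$ almost surely, see Section \ref{SEC:LOCAL}. Define the deterministic set
\[
 \Sigma=\{t>0\ |\ \P[\mathcal{R}_t]<1\}.
\]
The first theorem does not require (H).

\begin{Theorem}\label{TH1}
Let $u$ be a Leray--Hopf solution of \eqref{NS}.
\begin{enumerate}
\item[(a)] For every $t>0$, every polynomial $\Phi:H^k\to\R^d$ and every Borel set $O\subset\R^d$ of Lebesgue measure zero,
\[
 \P\big[\mathcal{R}_t,\ D\Phi(u(t))\A=\R^d,\ \Phi(u(t))\in O\big]=0.
\]
\item[(b)] The set $\Sigma$ has zero $\frac12$-dimensional Hausdorff measure. It is empty if $u$ is stationary.
\end{enumerate}
\end{Theorem}

Part (b) is an averaged form of the classical bound of Leray and Scheffer on singular times \cite{Sch76}; compare \cite{FR02} for stationary solutions. The new assertion is (a). Under (H) it leads to our main result.

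\begin{Theorem}\label{TH2}
Suppose that (H) holds, and let $u$ be a Leray--Hopf solution of \eqref{NS}. Let $\Phi:H^k\to\R^d$ be a polynomial whose derivative is surjective at one point at least. Then $\Phi(u(t))$ has a density with respect to the Lebesgue measure for every $t\in(0,\infty)\setminus\Sigma$. If $u$ is stationary, this holds for every $t$.
\end{Theorem}

For linear observables the density has some regularity. Under (H), the hypothesis of the next theorem holds for every surjective $L$.

\begin{Theorem}\label{TH3}
Let $u$ be a Leray--Hopf solution of \eqref{NS}, and let $L:H^k\to\R^d$ be linear and continuous with $L\A=\R^d$.
\begin{enumerate}
\item[(a)] If $u$ is stationary, then the density of $Lu(t)$ belongs to $B^\lambda_{1,\infty}(\R^d)$. The exponent $\lambda>0$ depends only on $L$, $\theta$ and $g_1,\dots,g_m$.
\item[(b)] In general there is a set $\Sigma'\supset\Sigma$ of Hausdorff dimension at most $\frac12$, independent of $L$, such that for each $t\in(0,\infty)\setminus\Sigma'$ the density of $Lu(t)$ belongs to $B^\lambda_{1,\infty}(\R^d)$ for some $\lambda>0$.
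\end{enumerate}
\end{Theorem}

\begin{Remark}
We do not know whether the exceptional times can be removed for non-stationary solutions. For directly forced modes, \cite{DR14} needs none. For $t\in\Sigma$ and a surjective linear $\Phi$ on $H$, our proof shows under (H) that the singular part of the law of $\Phi(u(t))$ has mass at most $1-\P[\mathcal{R}_t]$. A singular part would thus force blow-up, with positive probability, exactly at the deterministic time $t$.
\end{Remark}

For stationary solutions with forcing on Fourier modes we obtain a sharp criterion.

\begin{Corollary}
Let $f=0$, let $Z$ be a Brownian motion, and let $g_1,\dots,g_m$ be a basis of $H_\cK$. The following are equivalent.
\begin{enumerate}
\item[(a)] The set $\cK$ generates $\Z^3$.
\item[(b)] For every stationary Leray--Hopf solution, every finite-dimensional orthogonal projection of $u(t)$ has a density.
\end{enumerate}
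In this case the law of any stationary solution gives no mass to Borel subsets of $H$ of finite Hausdorff dimension.
\end{Corollary}

\begin{proof}
Lemma \ref{LEM:H} and Theorem \ref{TH2} show that (a) implies (b). The fields with Fourier support in the group generated by $\cK$ form a subspace that is invariant under the Galerkin systems. The construction of \cite{FG95} therefore yields a stationary solution in this subspace, and it violates (b) if (a) fails. Finally, a set of dimension less than $d$ is mapped to a Lebesgue null set by any projection of rank $d$.
\end{proof}

\section{Main ingredients in the proofs}

\subsection{Discrete integration by parts}

For $\eta\in(0,1)$, let $C_b^\eta(\R^d)$ be the space of bounded $\eta$-H\"older functions with its usual norm. The next lemma originates in \cite{DR14,DF13}. It is the isotropic case of the lemma in \cite[Section 3.1]{FJR18}.

\begin{Lemma}\label{LEM:IBP}
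Let $\eta,\lambda>0$ with $\eta+\lambda<1$. Let $q$ be a finite measure on $\R^d$ such that, for some $C_0>0$,
\[
 \Big|\int_{\R^d}\Delta_h\phi\,dq\Big|\leq C_0\|\phi\|_{C_b^\eta}|h|^{\eta+\lambda},\qquad \phi\in C_b^\eta(\R^d),\ |h|\leq1.
\]
Then $q$ has a density whose norm in $B^\lambda_{1,\infty}(\R^d)$ is at most $C(q(\R^d)+C_0)$, where $C=C(d,\eta,\lambda)$.
\end{Lemma}

\subsection{The signature of the noise and its smoothing property}\label{SEC:SIG}

We use words $I$ in the letters $0,1,\dots,m$, including the empty word $\emptyset$, and write $IJ$ for concatenation. The letter $0$ has weight $2$ and the other letters have weight $1$. The weight $\|I\|$ of a word is the sum of the weights of its letters. Fix an integer $N\geq2$. Let $\mathcal{T}$ be the algebra with orthonormal basis $(e_I)_{\|I\|\leq N}$ and unit $e_\emptyset=1$, in which $e_Ie_J=e_{IJ}$ if $\|IJ\|\leq N$ and $e_Ie_J=0$ otherwise. The dilations $\delta_re_I=r^{\|I\|}e_I$, $r>0$, are automorphisms of $\mathcal{T}$.

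Let $\mathfrak{g}\subset\mathcal{T}$ be the Lie algebra generated by $e_0,\dots,e_m$, and let $\fn$ be its ideal generated by $e_1,\dots,e_m$. Then $\mathfrak{g}=\R e_0\oplus\fn$. The set $\cG=\exp\mathfrak{g}$ is a nilpotent group with normal subgroup $\cN=\exp\fn$. The maps $\exp$ and $\log$ are polynomial and inverse to each other, and $\exp$ carries the Lebesgue measure of $\fn$ to a bi-invariant Haar measure on $\cN$.

Put $Z_0(t)=t$ and define the iterated Stratonovich integrals and the \emph{signature} by
\[
 S_\emptyset(s,t)=1,\qquad S_{Ij}(s,t)=\int_s^tS_I(s,r)\circ dZ_j(r),\qquad S(s,t)=\sum_{\|I\|\leq N}S_I(s,t)e_I.
\]
With $Q=\sigma\sigma^\top$, the It\^o form of this recursion is
\begin{align}\label{ITO}
 dS_{I0}=S_I\,dr,\qquad dS_{Ij}=S_I\,dZ_j+\tfrac12Q_{ij}S_J\,dr\quad (j\geq1).
\end{align}
The last term is present only if $I=Ji$ with $i\geq1$. We use two standard facts, see \cite{B04,FV10}: almost surely,
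\[
 S(s,t)=S(s,r)S(r,t)\quad(s\leq r\leq t),\qquad S(s,t)\in\exp((t-s)e_0)\,\cN.
\]
We write $\widehat S(s,t)$ for the signature obtained when $Z$ is replaced on $[s,t]$ by the frozen process $\sigma(s)W$. The following estimate plays the role that the smoothing assumption on the noise has in \cite{FJR18}.

\begin{Proposition}\label{PROP:SMOOTH}
There is $\kappa\in(0,1)$, depending only on $N$ and $\theta$, with the following property. Let $0\leq s<t\leq T$ with $\e=t-s\leq1$, let $\ell\in\fn$, and let $F:\Omega\times\cG\to\R$ be bounded and $\F_s\otimes\mathcal{B}(\cG)$-measurable. Then
\[
 \big|\E[F(\cdot,S(s,t)\exp\ell)]-\E[F(\cdot,S(s,t))]\big|\leq C\|F\|_\infty\big(|\ell|\e^{-N/2}\big)^\kappa,
\]
where $C$ depends only on $N$, $m$, $T$ and the constants in (A).
\end{Proposition}

\subsection{Structure of the work}

Section 4 turns Proposition \ref{PROP:SMOOTH} into a density estimate for processes that admit a Taylor expansion. In Section 5 we build such processes from a Leray--Hopf solution and prove Theorems \ref{TH1}--\ref{TH3}. Proposition \ref{PROP:SMOOTH} is proved in Section 6, independently of Sections 4 and 5. Section 7 verifies (H) and gives examples, and the appendix contains moment bounds for iterated integrals. Constants $C$ may change from line to line, and $\|\cdot\|_{L^p(\Omega)}$ is abbreviated to $\|\cdot\|_{L^p}$.

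\section{A general criterion for existence of a density}

\subsection{Description of the model}

Fix $0\leq t_0<t\leq T$ with $t-t_0\leq1$. Let $(c_I)_{\|I\|\leq N+2}$ be progressively measurable $\R^d$-valued processes on $[t_0,t]$ with the following properties.
\begin{enumerate}
\item[(B1)] For $\|I\|\leq N$, the process $c_I$ is continuous and satisfies
\begin{align}\label{SYSTEM}
 dc_I=\Big(c_{0I}+\frac12\sum_{i,j=1}^mQ_{ij}c_{ijI}\Big)dr+\sum_{j=1}^mc_{jI}\,dZ_j.
\end{align}
\item[(B2)] There is $K\geq1$ such that $\|c_I(r)\|_{L^2}\leq K$ for all $r\in[t_0,t]$ and $\|I\|\leq N+2$.
\end{enumerate}
Equation \eqref{SYSTEM} is the It\^o form of $dc_I=\sum_{j=0}^mc_{jI}\circ dZ_j$. The coefficients of weight $N+1$ and $N+2$ are not required to be continuous. We are interested in $X=c_\emptyset$.

For $x=\sum x_Ie_I\in\mathcal{T}$, write $\langle c(r),x\rangle=\sum_{\|I\|\leq N}x_Ic_I(r)$. Fix $\ell_1,\dots,\ell_d\in\fn$ and let $M(r)$ be the $d\times d$ matrix with columns $\langle c(r),\ell_i\rangle$. Our weight is
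\[
 \rho(r)=1\wedge\inf_{|y|=1}|M(r)y|.
\]
It vanishes exactly when these columns fail to span $\R^d$. In this section, constants depend on $N,m,d,T,\ell_1,\dots,\ell_d$ and the constants in (A), but not on the family $(c_I)$, $K$, $t_0$ or $t$.

\subsection{H\"older regularity in time}

\begin{Lemma}\label{LEM:RHO}
For $s\in[t_0,t]$ one has $\E[|\rho(t)-\rho(s)|]\leq CK(t-s)^{1/2}$.
\end{Lemma}

\begin{proof}
By \eqref{SYSTEM}, (B2) and Lemma \ref{LEM:APP}(a), $\|c_I(t)-c_I(s)\|_{L^2}\leq CK(t-s)^{1/2}$ for $\|I\|\leq N$. It remains to note that $|\rho(t)-\rho(s)|\leq|M(t)-M(s)|$ in the operator norm.
\end{proof}

\subsection{The approximation}

For $\e\in(0,t-t_0]$ we freeze all coefficients at time $t-\e$ and set
\[
 X^\e=\langle c(t-\e),S(t-\e,t)\rangle.
\]

\begin{Proposition}\label{PROP:TAYLOR}
One has $\|X(t)-X^\e\|_{L^2}\leq CK\e^{(N+1)/2}$.
\end{Proposition}

\begin{proof}
Let $s=t-\e$. For $r\in[s,t]$ put
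\[
 P_I(r)=\sum_{J:\ \|JI\|\leq N}c_{JI}(s)S_J(s,r),
\]
so that $P_I=0$ if $\|I\|>N$. Sorting the words $J$ by their last letters and using \eqref{ITO}, we see that $(P_I)$ solves \eqref{SYSTEM} on $[s,t]$. Hence so does $R_I=c_I-P_I$, and $R_I(s)=0$ for $\|I\|\leq N$. We claim that
\[
 b_I:=\sup_{r\in[s,t]}\|R_I(r)\|_{L^2}\leq CK\e^{(N+1-\|I\|)/2},\qquad\|I\|\leq N+2.
\]
For $\|I\|>N$ this follows from (B2) and $\e\leq1$. For $\|I\|\leq N$, Lemma \ref{LEM:APP}(a) gives
\[
 b_I\leq C\e\Big(b_{0I}+\sum_{i,j=1}^mb_{ijI}\Big)+C\e^{1/2}\sum_{j=1}^mb_{jI}.
\]
The claim follows by downward induction on $\|I\|$. The case $I=\emptyset$ is the assertion.
\end{proof}

\subsection{Main estimate}

\begin{Proposition}\label{PROP:MAIN}
Let $\eta\in(0,1)$. For all $\e\in(0,t-t_0]$, $\varrho\in(0,1]$, $|h|\leq1$ and $\phi\in C_b^\eta(\R^d)$,
\[
 \big|\E[\rho(t)\Delta_h\phi(X(t))]\big|\leq C\|\phi\|_{C_b^\eta}\Big(|h|^\eta\big(K\e^{1/2}+(\varrho\e^{-N/2})^\kappa\big)+K\big(\e^{(N+1)/2}+\varrho^2\big)^\eta+\frac{|h|}{\varrho}\Big).
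\]
\end{Proposition}

\begin{proof}
We may assume $\|\phi\|_{C_b^\eta}\leq1$. Then $\|\Delta_h\phi\|_\infty\leq|h|^\eta$ and $|\Delta_h\phi(x)-\Delta_h\phi(y)|\leq2|x-y|^\eta$. Put $s=t-\e$ and $S=S(s,t)$. On an extension of the probability space, let $\xi$ be an $\R^d$-valued random variable that is independent of $\F$ and has a density $\psi\in C_c^\infty(\R^d)$. Let $M'$ be the matrix with columns $\langle c(s),S\ell_i\rangle$, and set
\[
 X'=\Big\langle c(s),S\exp\Big(\varrho\sum_{i=1}^d\xi_i\ell_i\Big)\Big\rangle,\qquad X''=X^\e+\varrho M'\xi.
\]
The quantity to be estimated is at most $R_1+\dots+R_5$, where
\begin{align*}
 R_1&=\big|\E[(\rho(t)-\rho(s))\Delta_h\phi(X(t))]\big|,&
 R_2&=\E\big[|\Delta_h\phi(X(t))-\Delta_h\phi(X^\e)|\big],\\
 R_3&=\big|\E[\rho(s)(\Delta_h\phi(X^\e)-\Delta_h\phi(X'))]\big|,&
 R_4&=\E\big[|\Delta_h\phi(X')-\Delta_h\phi(X'')|\big],\\
 R_5&=\big|\E[\rho(s)\Delta_h\phi(X'')]\big|.
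\end{align*}
Lemma \ref{LEM:RHO} gives $R_1\leq CK|h|^\eta\e^{1/2}$. Proposition \ref{PROP:TAYLOR} and Jensen's inequality give $R_2\leq CK\e^{\eta(N+1)/2}$.

For $R_3$ we condition on $\xi$ and apply Proposition \ref{PROP:SMOOTH} to $F(\omega,x)=\rho(s)\Delta_h\phi(\langle c(s),x\rangle)$. Since $\|F\|_\infty\leq|h|^\eta$ and $\xi$ is bounded, we get $R_3\leq C|h|^\eta(\varrho\e^{-N/2})^\kappa$.

Expanding the exponential shows that $|X'-X''|\leq C\varrho^2|c(s)||S|$. By (B2) and Lemma \ref{LEM:APP}(b), it follows that $R_4\leq CK\varrho^{2\eta}$.

For $R_5$, note first that the same two bounds give
\[
 \E[|M'-M(s)|]\leq C\E[|c(s)||S-1|]\leq CK\e^{1/2}.
\]
Let $\Omega'=\{|M'-M(s)|<\rho(s)/2\}$. Outside $\Omega'$ we have $\rho(s)\leq2|M'-M(s)|$, so the complement of $\Omega'$ contributes at most $CK|h|^\eta\e^{1/2}$ to $R_5$. On $\Omega'$ the matrix $M'$ is invertible, and its inverse has norm at most $2/\rho(s)$. Integrating over $\xi$, we obtain on $\Omega'$
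\begin{align*}
 \big|\E[\Delta_h\phi(X'')\,|\,\F]\big|&=\Big|\int_{\R^d}\phi(X^\e+\varrho M'y)\big(\psi(y-(\varrho M')^{-1}h)-\psi(y)\big)dy\Big|
 \leq\frac{2\|\nabla\psi\|_{L^1}|h|}{\varrho\,\rho(s)}.
\end{align*}
The weight cancels the factor $1/\rho(s)$. Hence $R_5\leq CK|h|^\eta\e^{1/2}+C|h|/\varrho$, which completes the proof.
\end{proof}

\subsection{Existence of the density}

\begin{Theorem}\label{TH:GEN}
There is $\lambda_0\in(0,1)$, depending only on $N$ and $\theta$, such that under (B1) and (B2) the measure $q=\E[\rho(t)\one_{\{X(t)\in\,\cdot\,\}}]$ has a density with norm at most $CK(t-t_0)^{-N/2}$ in $B^{\lambda_0}_{1,\infty}(\R^d)$.
\end{Theorem}

\begin{proof}
For $0<|h|\leq1$ put $x=|h|^{1/(4N+2)}$. Apply Proposition \ref{PROP:MAIN} with
\[
 \eta=\frac1{8N+4},\qquad\e=x^8(t-t_0),\qquad\varrho=x^{4N+1}.
\]
These choices give
\[
 \e^{1/2}\leq x^4,\qquad\varrho\e^{-N/2}=x(t-t_0)^{-N/2},\qquad\e^{(N+1)/2}+\varrho^2\leq2|h|x^2,\qquad\frac{|h|}\varrho=|h|^\eta x^{1/2}.
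\]
Consequently
\[
 \Big|\int\Delta_h\phi\,dq\Big|\leq CK(t-t_0)^{-N/2}\|\phi\|_{C_b^\eta}|h|^\eta x^{\min\{\kappa,2\eta\}}.
\]
Lemma \ref{LEM:IBP} applies with $\lambda_0=\min\{\kappa,2\eta\}/(4N+2)$.
\end{proof}

\section{Application to the Navier--Stokes equations}

Let $u$ be a Leray--Hopf solution. We set $\|v\|_1=\infty$ for $v\notin H^1$. Constants may now also depend on $\nu,f,g_1,\dots,g_m$ and on the observable.

\subsection{Intervals of regularity}\label{SEC:LOCAL}

The next lemma is a pathwise version of classical estimates, see \cite{FGT81,T95}. We include the argument because we need polynomial dependence on the length of the interval. The use of weak--strong uniqueness to pass information on densities to weak solutions follows \cite[Section 3]{DR14} and \cite{R14}.

\begin{Lemma}\label{LEM:LOCAL}
There are constants $c_*\in(0,1]$ and $C_k$, $k\geq1$, such that the following holds almost surely for each admissible $s$. Suppose that $s<s'\leq s+\e$ and
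\[
 \e\big(1+\|u(s)\|_1^2\big)^2\leq c_*,\qquad\sup_{r\in[s,s']}|Z(r)-Z(s)|\leq1.
\]
Then $u-w$ is continuously differentiable on $(s,s']$ in every $H^k$, and
\begin{align}\label{HK}
 \|u(r)\|_k^2\leq C_k\,\e^{-1/2}(r-s)^{1-k},\qquad r\in(s,s'],\ k\geq1.
\end{align}
\end{Lemma}

\begin{proof}
Put $\widetilde w=w-w(s)$, which is bounded on $[s,s']$ by a constant in each $H^k$. We construct $\widetilde u=y+\widetilde w$, where
\[
 \partial_ry+\nu Ay+B(\widetilde u,\widetilde u)=f-\nu A\widetilde w,\qquad y(s)=u(s).
\]
The following estimates hold for the Galerkin approximations of $y$ and pass to the limit. Let $Y_k=1+\|y\|_k^2$. We use $\|B(\widetilde u,\widetilde u)\|_{k-1}\leq C\|\widetilde u\|_\infty\|\widetilde u\|_k$ and Agmon's inequality $\|\widetilde u\|_\infty^2\leq C\|\widetilde u\|_1\|\widetilde u\|_2$. Testing the equation with $A^ky$ and applying Young's inequality gives
\[
 Y_1'+\nu Y_2\leq CY_1^3,\qquad Y_k'+\nu Y_{k+1}\leq C(1+\|\widetilde u\|_\infty^2)Y_k\quad(k\geq2).
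\]
If $c_*$ is small, the first inequality yields $Y_1\leq2Y_1(s)\leq2\e^{-1/2}$ on $[s,s']$ and $\int_s^{s'}Y_2\,dr\leq C\e^{-1/2}$. Hence
\[
 \int_s^{s'}\|\widetilde u\|_\infty^2dr\leq C\int_s^{s'}(Y_1Y_2)^{1/2}dr\leq C.
\]
Multiply the second inequality by $(r-s)^{k-1}$. Gronwall's lemma and induction on $k\geq2$ give
\[
 \sup_{r\in[s,s']}(r-s)^{k-1}Y_k+\int_s^{s'}(r-s)^{k-1}Y_{k+1}dr\leq C\int_s^{s'}(r-s)^{k-2}Y_k\,dr\leq C\e^{-1/2}.
\]
So $\widetilde u$ satisfies \eqref{HK}, and the equation gives the asserted differentiability of $\widetilde u-w$.

It remains to show that $z=u-\widetilde u$ vanishes. The function $\widetilde u-w$ lies in $L^2(s,s';H^2)$ and has a time derivative in $L^2(s,s';H)$. It therefore satisfies \eqref{ENERGY} with equality, and it may be used as a test function in (ii). Adding the two energy relations and subtracting the identity for $(u-w,\widetilde u-w)$, we obtain
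\[
 \frac12\|z(r)\|_0^2+\nu\int_s^r\|z\|_1^2dr'\leq-\int_s^r(B(z,\widetilde u),z)dr'\leq\int_s^r\big(\nu\|z\|_1^2+C\|\widetilde u\|_1^4\|z\|_0^2\big)dr'.
\]
Gronwall's lemma gives $z=0$.
\end{proof}

For admissible $s$ and $t\in(s,s+1]$ define
\[
 \Gamma_{s,t}=\Big\{(t-s)\big(1+\|u(s)\|_1^2\big)^2\leq c_*,\ \sup_{r\in[s,t]}|Z(r)-Z(s)|<1\Big\}.
\]
By Lemma \ref{LEM:LOCAL}, $\Gamma_{s,t}\subset\mathcal{R}_t\cap\{u(t)\in H^\infty\}$ up to a null set. Conversely, if $s_n\uparrow t$ are admissible, every point of $\mathcal{R}_t$ belongs to $\Gamma_{s_n,t}$ for large $n$. Thus, up to a null set,
\begin{align}\label{UNION}
 \mathcal{R}_t=\bigcup_n\Gamma_{s_n,t}.
\end{align}
By the inequalities of Markov and Doob, $\P[\Gamma_{s,t}^c]\leq C(t-s)^{1/2}(1+\E[\|u(s)\|_1^2])$. Set
\[
 \mathcal{E}(t,\e)=\int_{t-\e}^t\big(1+\E[\|u(r)\|_1^2]\big)dr,\qquad 0<\e<1\wedge t.
\]
On a subset of $[t-\e,t-\e/2]$ of positive measure, the integrand is at most $2\mathcal{E}(t,\e)/\e$. Hence there is an admissible $s\in[t-\e,t-\e/2]$ with
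\begin{align}\label{BAD}
 \P[\Gamma_{s,t}^c]\leq C\e^{-1/2}\mathcal{E}(t,\e).
\end{align}

\subsection{Brackets and localization}

For a polynomial $\Psi$ and $a\in H^\infty$, define on $H^\infty$
\[
 \partial_a\Psi(v)=D\Psi(v)a,\qquad V_0\Psi(v)=D\Psi(v)\big(f-\nu Av-B(v,v)\big),\qquad V_j=\partial_{g_j}\quad(j\geq1).
\]
If $\Psi$ is a polynomial on $H^k$, these functions extend to polynomials on $H^{k+2}$. For a word $I=i_1\dots i_n$ put $V_I=V_{i_1}\circ\dots\circ V_{i_n}$, and let $V_\emptyset$ be the identity.

\begin{Lemma}\label{LEM:BRACKET}
For each $a\in\A$ there is an element $\ell=\sum_I\ell_Ie_I$ of the free Lie algebra over $e_0,\dots,e_m$, lying in the ideal generated by $e_1,\dots,e_m$, such that $\sum_I\ell_IV_I=\partial_a$. It can be chosen independently of $\nu$ and $f$.
\end{Lemma}

\begin{proof}
The elements $a$ with this property form a linear space that contains $g_1,\dots,g_m$. Since $V_IV_J=V_{IJ}$, the map $e_I\mapsto V_I$ sends commutators to commutators. A direct computation gives
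\[
 [\partial_a,V_0]\Psi(v)=-D\Psi(v)\big(\nu Aa+B(a,v)+B(v,a)\big),\qquad[\partial_b,[\partial_a,V_0]]=-\partial_{B(a,b)+B(b,a)}.
\]
So the space is stable under $(a,b)\mapsto B(a,b)+B(b,a)$, and it contains $\A$.
\end{proof}

\begin{Proposition}\label{PROP:LOC}
Let $\Phi:H^k\to\R^d$ be a polynomial, let $a_1,\dots,a_d\in\A$ and let $T>0$. There are constants $\lambda_0,p,C>0$ with the following property. For every admissible $s$ and every $t\in(s,s+1]$ with $t\leq T$, there are random variables $X_*\in\R^d$ and $\rho_*\in[0,1]$ such that:
\begin{enumerate}
\item[(a)] almost surely on $\Gamma_{s,t}$,
\[
 X_*=\Phi(u(t)),\qquad\rho_*=1\wedge\inf_{|y|=1}\Big|\sum_{i=1}^dy_iD\Phi(u(t))a_i\Big|;
\]
\item[(b)] the measure $\E[\rho_*\one_{\{X_*\in\,\cdot\,\}}]$ has a density with norm at most $C(t-s)^{-p}$ in $B^{\lambda_0}_{1,\infty}(\R^d)$.
\end{enumerate}
The exponents $\lambda_0$ and $p$ depend only on $\Phi$, $\theta$, the $a_i$ and the $g_j$.
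\end{Proposition}

\begin{proof}
Let $\ell_1,\dots,\ell_d$ correspond to $a_1,\dots,a_d$ by Lemma \ref{LEM:BRACKET}. Choose $N\geq2$ at least as large as the weight of every word that occurs in them, and regard them as elements of $\fn$. Put $\e=t-s$, $t_0=s+\e/2$ and
\[
 \tau=\inf\{r\geq s\ |\ |Z(r)-Z(s)|\geq1\},\qquad\chi(r)=\one_{\{\e(1+\|u(s)\|_1^2)^2\leq c_*\}}\one_{\{r<\tau\}}.
\]
Then $\Gamma_{s,t}=\{\chi(t)=1\}$. The finitely many functions $V_I\Phi$, $\|I\|\leq N+2$, are polynomials on a common space $H^n$. Lemma \ref{LEM:LOCAL} with $s'=\tau\wedge t$ therefore gives $p_0\geq0$, depending only on $k$, $N$ and the degree of $\Phi$, such that
\begin{align}\label{COEFF}
 |V_I\Phi(u(r))|\leq C\e^{-p_0}\qquad\text{if }\|I\|\leq N+2,\ r\in[t_0,t]\text{ and }\chi(r)=1.
\end{align}

As long as $\chi=1$ on $[t_0,t]$, we have $u=v+\sum_jg_jZ_j$, where $v$ is adapted and continuously differentiable in each Sobolev space, with $v'=f-\nu Au-B(u,u)$. For a polynomial $\Psi$, the function $z\mapsto\Psi(v(r)+\sum_jg_jz_j)$ is a polynomial on $\R^m$ whose coefficients are continuously differentiable in $r$. The finite-dimensional It\^o formula gives
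\[
 d\Psi(u)=\Big(V_0\Psi(u)+\frac12\sum_{i,j=1}^mQ_{ij}V_iV_j\Psi(u)\Big)dr+\sum_{j=1}^mV_j\Psi(u)\,dZ_j.
\]
Thus the processes $V_I\Phi(u(r))$ solve \eqref{SYSTEM} on this stochastic interval.

We extend them to all of $[t_0,t]$. For $N<\|I\|\leq N+2$, put $c_I(r)=\chi(r)V_I\Phi(u(r))$, understood as zero when $\chi(r)=0$. For $\|I\|\leq N$, define $c_I$ in decreasing order of weight by \eqref{SYSTEM}, with initial value $\chi(t_0)V_I\Phi(u(t_0))$. Then (B1) holds. By \eqref{COEFF}, Lemma \ref{LEM:APP}(a) and downward induction, (B2) holds with $K=C\e^{-p_0}$. The event $\{\chi(t_0)=1\}$ belongs to $\F_{t_0}$ and $\tau$ is a stopping time. Hence another downward induction shows that $c_I(r)=V_I\Phi(u(r))$ whenever $\chi(r)=1$.

In particular, on $\Gamma_{s,t}$ we have $c_\emptyset(t)=\Phi(u(t))$ and $\langle c(t),\ell_i\rangle=D\Phi(u(t))a_i$. So (a) holds for $X_*=c_\emptyset(t)$ and $\rho_*=\rho(t)$. Theorem \ref{TH:GEN} gives (b) with $p=p_0+N/2$.
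\end{proof}

\subsection{Proof of Theorem \ref{TH1}}

(a) Each $\A_n$ is finite-dimensional, so $\A$ is spanned by a countable set. If $D\Phi(u(t))\A=\R^d$, then $D\Phi(u(t))a_1,\dots,D\Phi(u(t))a_d$ are linearly independent for some $a_1,\dots,a_d$ from this set. By \eqref{UNION}, it suffices to fix $a_1,\dots,a_d$ and an admissible $s$, and to show that the event
\[
 \Gamma_{s,t}\cap\{D\Phi(u(t))a_1,\dots,D\Phi(u(t))a_d\text{ are linearly independent}\}\cap\{\Phi(u(t))\in O\}
\]
is null. By Proposition \ref{PROP:LOC}(a), it is contained in $\{\rho_*>0,\ X_*\in O\}$ up to a null set. The latter event is null, because $\E[\rho_*\one_O(X_*)]=0$ by Proposition \ref{PROP:LOC}(b).

(b) The function $r\mapsto1+\E[\|u(r)\|_1^2]$ is locally integrable. By \cite[Section 2.4.3]{EG92}, for each $\gamma\in(0,1)$ the set
\[
 \Sigma_\gamma=\Big\{t>0\ \Big|\ \limsup_{\e\to0}\e^{-\gamma}\mathcal{E}(t,\e)>0\Big\}
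\]
has zero $\gamma$-dimensional Hausdorff measure. By \eqref{UNION} and \eqref{BAD}, $\Sigma\subset\Sigma_{1/2}$. If $u$ is stationary, then $\E[\|u(r)\|_1^2]$ is constant, and it is finite by (i). In that case $\mathcal{E}(t,\e)$ is a constant multiple of $\e$, and $\Sigma_{1/2}$ is empty.

\subsection{Proof of Theorem \ref{TH2}}

We first show that, for every $t>0$ and every polynomial $\Psi:H^k\to\R$ that is not identically zero,
\begin{align}\label{ZERO}
 \P[\mathcal{R}_t,\ \Psi(u(t))=0]=0.
\end{align}
We argue by induction on the degree, the case of a constant being clear. If $\Psi$ is not constant, (H) provides $a\in\A$ such that $\partial_a\Psi$ is not identically zero. This polynomial has lower degree, so $\partial_a\Psi(u(t))\neq0$ almost surely on $\mathcal{R}_t$. Theorem \ref{TH1}(a) with $d=1$ and $O=\{0\}$ now gives \eqref{ZERO}.

Let $D\Phi(v_0)$ be surjective. By (H), $D\Phi(v_0)\A$ is a dense subspace of $\R^d$, hence equal to $\R^d$. So there are $a_1,\dots,a_d\in\A$ such that the polynomial
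\[
 \Psi(v)=\det\big(D\Phi(v)a_1,\dots,D\Phi(v)a_d\big)
\]
does not vanish at $v_0$. By \eqref{ZERO}, $D\Phi(u(t))\A=\R^d$ almost surely on $\mathcal{R}_t$. Theorem \ref{TH1}(a) then shows that $\P[\mathcal{R}_t,\ \Phi(u(t))\in O]=0$ for every Lebesgue null set $O$ and every $t>0$. For $t\notin\Sigma$ this is the assertion. The stationary case follows from Theorem \ref{TH1}(b).

\subsection{Proof of Theorem \ref{TH3}}

Suppose that $t>0$ and $\gamma\in(\frac12,1]$ satisfy
\begin{align}\label{GAMMA}
 \mathcal{E}(t,\e)\leq C\e^\gamma\qquad\text{for all small }\e.
\end{align}
Then $t\notin\Sigma$, and $Lu(t)$ has a density $g$ by Theorem \ref{TH1}(a). Choose $a_1,\dots,a_d\in\A$ such that $La_1,\dots,La_d$ is the canonical basis of $\R^d$. For small $\e$, take $s$ as in \eqref{BAD} and let $g_\e$ be the density in Proposition \ref{PROP:LOC}(b) for $\Phi=L$. On $\Gamma_{s,t}$ we have $X_*=Lu(t)$ and $\rho_*=1$. Therefore
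\[
 \|g-g_\e\|_{L^1}\leq2\P[\Gamma_{s,t}^c]\leq C\e^{\gamma-1/2},
\]
and, for $|h|\leq1$,
\[
 \|\Delta_hg\|_{L^1}\leq C\e^{\gamma-1/2}+C\e^{-p}|h|^{\lambda_0}.
\]
For small $h$ take $\e=|h|^{\lambda_0/(p+\gamma-1/2)}$; for the remaining $h$ use $\|\Delta_hg\|_{L^1}\leq2$. This shows that
\[
 g\in B^\lambda_{1,\infty}(\R^d),\qquad\lambda=\frac{\lambda_0(\gamma-1/2)}{p+\gamma-1/2}.
\]
A stationary solution satisfies \eqref{GAMMA} with $\gamma=1$, which proves (a). For (b), let $\Sigma'=\bigcap_{\gamma\in(1/2,1)}\Sigma_\gamma$. This set contains $\Sigma_{1/2}$ and has Hausdorff dimension at most $\frac12$. Every $t\notin\Sigma'$ satisfies \eqref{GAMMA} for some $\gamma>\frac12$.

\section{On the smoothing property of the noise}

We write $d_{TV}$ for the total variation norm of the difference of two laws. We start with Brownian noise. The next lemma is the only place where Malliavin calculus enters, through H\"ormander's theorem for a fixed finite-dimensional diffusion.

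\begin{Lemma}\label{LEM:BM}
Let $S^W(0,r)$ be the signature for $Z=W$. Then
\[
 d_{TV}\big(S^W(0,1)\exp\ell,\ S^W(0,1)\big)\leq C|\ell|,\qquad\ell\in\fn.
\]
\end{Lemma}

\begin{proof}
The process $Y(r)=\exp(-re_0)S^W(0,r)$ takes values in $\cN$ and solves
\[
 dY=U(Y)dr+\sum_{j=1}^mU_{e_j}(Y)\circ dW_j,\qquad U(y)=ye_0-e_0y,\quad U_\ell(y)=y\ell.
\]
These vector fields satisfy $[U_\ell,U_{\ell'}]=U_{[\ell,\ell']}$ and $[U_\ell,U]=U_{[\ell,e_0]}$. The ideal $\fn$ is the smallest subspace that contains $e_1,\dots,e_m$ and is stable under brackets with $e_0,\dots,e_m$. Hence the parabolic H\"ormander condition holds at every point of $\cN$.

In the coordinates $\log:\cN\to\fn$ the vector fields are polynomial. The flow $y\mapsto\exp(-re_0)\,y\,S^W(0,r)$ and its inverse are polynomial in $\log y$, $r$ and $S^W(0,r)$. So the solution, the derivatives of the flow and the inverse Jacobian have moments of all orders, uniformly on $[0,1]$. Under these conditions, the probabilistic form of H\"ormander's theorem \cite[Section 4]{H11} states that $\log Y(1)$ is smooth in the sense of Malliavin, with a Malliavin matrix whose inverse has moments of all orders. Such a random vector has a density in the Schwartz class \cite[Proposition 2.1.5]{N06}.

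Let $\pi$ be the corresponding density of $Y(1)$ with respect to the Haar measure. Since $U_\ell$ has polynomial coefficients that are linear in $\ell$, we have $\|U_\ell\pi\|_{L^1}\leq C|\ell|$. Integrating along $r\mapsto\exp(-r\ell)$ and using right invariance, we get $\|\pi(\cdot\exp(-\ell))-\pi\|_{L^1}\leq C|\ell|$. The assertion follows because $S^W(0,1)=\exp(e_0)Y(1)$.
\end{proof}

For a general noise we use the freezing argument a second time, now on the group. The dilations assign to each direction its own scale, as the anisotropy does in \cite{FJR18}.

\begin{proof}[Proof of Proposition \ref{PROP:SMOOTH}]
For $\cG$-valued random variables $Y,Y'$, possibly defined on an extension of $\Omega$, set
\[
 \dist(Y,Y')=\sup\big|\E[F(\cdot,Y)]-\E[F(\cdot,Y')]\big|,
\]
where the supremum is over all $\F_s\otimes\mathcal{B}(\cG)$-measurable $F$ with $|F|\leq1$. This is the total variation distance between the laws of $(\omega,Y)$ and $(\omega,Y')$ on that $\sigma$-field. It is unchanged if $Y$ and $Y'$ are multiplied on the right by the same deterministic element. Write $S=S(s,t)$. For $0<r\leq\sqrt\e$ define
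\[
 Y_r=S(s,t-r^2)\widehat S(t-r^2,t),\qquad\Xi_r=\widehat S(t-r^2,t)^{-1}S(t-r^2,t).
\]
Then $S=Y_r\Xi_r$ and $\Xi_r\in\cN$.

\emph{Step 1: smoothing by the frozen noise.} Let $\Theta$ be the automorphism of $\mathcal{T}$ that fixes $e_0$ and maps $e_i$ to $\sum_j\sigma_{ji}(t-r^2)e_j$ for $i\geq1$. It preserves $\fn$ and commutes with the dilations, and $\Theta^{-1}$ is bounded by a constant. Conditionally on $\F_{t-r^2}$, the factor $\widehat S(t-r^2,t)$ has the law of $\Theta\delta_r\widetilde S$, where $\widetilde S$ is an independent copy of $S^W(0,1)$. Moreover,
\[
 (\Theta\delta_r\widetilde S)\exp\ell=\Theta\delta_r\big(\widetilde S\exp(\delta_{1/r}\Theta^{-1}\ell)\big).
\]
The factor $S(s,t-r^2)$ is $\F_{t-r^2}$-measurable, so Lemma \ref{LEM:BM} gives
\begin{align}\label{STEP1}
 \dist(Y_r\exp\ell,Y_r)\leq C|\delta_{1/r}\ell|,\qquad\ell\in\fn.
\end{align}

\emph{Step 2: the error of freezing.} Put $x=\delta_{1/r}S(t-r^2,t)$ and $\widehat x=\delta_{1/r}\widehat S(t-r^2,t)$. Then $\delta_{1/r}\Xi_r=1+\widehat x^{-1}(x-\widehat x)$. The inverse and the logarithm are finite power series, so
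\[
 |\delta_{1/r}\log\Xi_r|\leq C(1+|x|+|\widehat x|)^n|x-\widehat x|
\]
for some $n=n(N)$. Lemma \ref{LEM:APP}(b),(c) and the Cauchy--Schwarz inequality give
\begin{align}\label{STEP2}
 \E[|\delta_{1/r}\log\Xi_r|]\leq Cr^\theta.
\end{align}
In particular $Y_r\to S$ in probability as $r\to0$.

\emph{Step 3: convergence in total variation.} Let $\xi$ be an $\fn$-valued random variable that is independent of $\F$ and has a smooth, compactly supported density. Put $\zeta_\varrho=\exp(\delta_\varrho\xi)$. Left invariance of the Haar measure gives $d_{TV}(\exp(\ell)\zeta_1,\zeta_1)\leq C|\ell|$, as at the end of the proof of Lemma \ref{LEM:BM}. By dilation,
\[
 d_{TV}(\exp(\ell)\zeta_\varrho,\zeta_\varrho)\leq C|\delta_{1/\varrho}\ell|,\qquad\ell\in\fn.
\]
Let $0<\varrho\leq r$. Conditioning on $\F$ and using \eqref{STEP2}, we obtain
\[
 \dist(S\zeta_\varrho,Y_r\zeta_\varrho)=\dist(Y_r\Xi_r\zeta_\varrho,Y_r\zeta_\varrho)\leq C\E[|\delta_{1/\varrho}\log\Xi_r|]\leq C(r/\varrho)^Nr^\theta.
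\]
Conditioning on $\xi$ and using \eqref{STEP1}, we obtain
\[
 \dist(Y_r\zeta_\varrho,Y_r)\leq C\E[|\delta_{\varrho/r}\xi|]\leq C\varrho/r.
\]
With $\alpha=\theta/(N+1)$, it follows that
\[
 \dist(S\zeta_\varrho,Y_r)\leq Cr^\alpha\qquad\text{whenever }\tfrac14r^{1+\alpha}\leq\varrho\leq r^{1+\alpha}.
\]
The value $\varrho=(r/2)^{1+\alpha}$ is allowed both for $r$ and for $r/2$. Hence $\dist(Y_r,Y_{r/2})\leq Cr^\alpha$, and the laws of $(\omega,Y_{2^{-n}r})$ converge in total variation. Testing against $\one_{\Omega'}(\omega)\varphi(x)$, with $\Omega'\in\F_s$ and $\varphi$ bounded and continuous, Step 2 identifies the limit as the law of $(\omega,S)$. Summing the geometric series gives
\begin{align}\label{STEP3}
 \dist(Y_r,S)\leq Cr^\alpha.
\end{align}

\emph{Step 4: conclusion.} By \eqref{STEP1} and \eqref{STEP3}, for every $0<r\leq\sqrt\e$,
\[
 \dist(S\exp\ell,S)\leq Cr^\alpha+C|\ell|r^{-N}.
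\]
Let $y=|\ell|\e^{-N/2}$ and $\kappa=\alpha/(N+\alpha)$. If $0<y\leq1$, the choice $r=\sqrt\e\,y^{1/(N+\alpha)}$ bounds the right-hand side by $Cy^\kappa$. If $y>1$, the assertion follows from $\dist\leq2$.
\end{proof}

\section{Some examples}

We begin with the criterion used in Example \ref{EX}(c). Saturation statements of this kind are known from the study of Galerkin systems and from control theory, see \cite{R04} and in particular \cite{Ne15}. We give a short proof to keep the paper self-contained.

\begin{Lemma}\label{LEM:H}
Let $\cK=-\cK$ be a finite subset of $\Z^3\setminus\{0\}$ that generates $\Z^3$, and suppose that $\A_0\supset H_\cK$. Then $\A$ contains all trigonometric polynomials in $H$. In particular, (H) holds.
\end{Lemma}

\begin{proof}
We complexify $\A$, $B$ and the dot product bilinearly, and put $\varphi_k(x)=e^{ik\cdot x}$. Let $\cL$ be the set of $k\in\Z^3\setminus\{0\}$ such that $a\varphi_k\in\A$ for all $a\in\C^3$ with $a\cdot k=0$. Then $\cK\subset\cL=-\cL$. If $a\cdot k=b\cdot l=0$ and $k+l\neq0$, then
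\begin{align}\label{TRIAD}
 B(a\varphi_k,b\varphi_l)+B(b\varphi_l,a\varphi_k)=i\,\Pi_{k+l}\big[(a\cdot l)b+(b\cdot k)a\big]\varphi_{k+l},
\end{align}
where $\Pi_{k+l}$ is the projection onto $(k+l)^\perp$.

\emph{Step 1.} Suppose that $a\varphi_k\in\A$, $a\cdot k=0$, $l\in\cL$, $a\cdot l\neq0$ and $|k|\neq|l|$. We show that $k+l\in\cL$. It suffices to check that the right-hand side of \eqref{TRIAD} is injective in $b\in l^\perp$. Assume that $(a\cdot l)b+(b\cdot k)a=z(k+l)$ with $z\in\C$. Taking dot products with $k$ and with $l$ gives
\[
 z(|k|^2+k\cdot l)=(a\cdot l)(b\cdot k)=z(|l|^2+k\cdot l).
\]
Hence $z=0$, then $b\cdot k=0$, and finally $b=0$. In particular, $\cL$ contains the sum of any two of its elements that are non-parallel and have different lengths.

\emph{Step 2.} Let $k,l\in\cL$ be non-parallel, of arbitrary lengths, and put $p=k+l$. Let $n\in\R^3$ be a unit normal to their plane. Taking $a=n$ and $b\cdot k\neq0$ in \eqref{TRIAD} shows that $n\varphi_p\in\A$. The set $\cL'=\{j\in\cL\ |\ j\cdot n\neq0\}$ is symmetric, and it is non-empty because $\cK$ spans $\R^3$.

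Suppose first that some $j\in\cL'$ has $|j|\neq|p|$. Step 1 gives $p\pm j\in\cL$. By the parallelogram law, we may choose the sign of $j$ so that $|p+j|\neq|j|$. Step 1 then gives $p=(p+j)-j\in\cL$.

It remains to exclude the case that all elements of $\cL'$ have length $|p|$. In that case no $q\in\cL\cap n^\perp$ has $|q|\neq|p|$. Otherwise, for $j\in\cL'$, both $j+q$ and $j-q$ would lie in $\cL'$ by Step 1, contradicting the parallelogram law. Thus $|k|=|l|=|k+l|$, and $|k-l|=\sqrt3\,|p|$. The preceding paragraph, applied to $k$ and $-l$, gives $k-l\in\cL\cap n^\perp$. This is a contradiction. So $k+l\in\cL$.

\emph{Step 3.} Let $k,l\in\cL$ be parallel with $k+l\neq0$, and choose $j\in\cL$ not parallel to them. By Step 2, the vectors $k+j$, $k+j+l$ and $(k+j+l)-j$ belong to $\cL$. Hence $\cL\cup\{0\}$ is a group containing $\cK$, and it equals $\Z^3$.
\end{proof}

Suppose now that (H) holds. Theorem \ref{TH2} applies to the following observables, and Theorem \ref{TH3} applies to the first two.
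\begin{enumerate}
\item[(a)] Any finite-dimensional orthogonal projection in $H$.
\item[(b)] The velocities $(u(t,x_1),\dots,u(t,x_n))$ at distinct points, or the gradient $\nabla u(t,x)$ as an element of the space of traceless matrices. Surjectivity is seen by taking curls of smooth fields supported near the points.
\item[(c)] The triple of energy, helicity and enstrophy, $\Phi(v)=\big(\|v\|_0^2,(v,\operatorname{curl}v),\|v\|_1^2\big)$. Its derivative is surjective when $v$, $\operatorname{curl}v$ and $Av$ are linearly independent. This is the case if $v$ is a sum of three eigenfields of $\operatorname{curl}$ with distinct eigenvalues.
\end{enumerate}

\begin{Example}
Let $u$, $f$ and the $g_j$ be planar, that is, independent of $x_3$ and with vanishing third component. Then every $t>0$ is almost surely regular, by the two-dimensional theory \cite{T95}. Theorem \ref{TH1} shows that $Lu(t)$ has a density for every $t>0$ whenever $L\A=\R^d$. For Brownian noise this is known from \cite{MP06,AKSS07}. Here it also holds for the multiplicative noise of Example \ref{EX}(b), whose coefficient need not be differentiable.
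\end{Example}

\section{Appendix}

We collect the moment bounds used above. The frozen signature $\widehat S$ was defined in Section \ref{SEC:SIG}.

\begin{Lemma}\label{LEM:APP}
Let $p\geq2$ and $0\leq s\leq t\leq T$ with $t-s\leq1$. For every progressively measurable process $\Upsilon$, every $j\geq1$ and every word $I$ with $\|I\|\leq N$,
\begin{enumerate}
\item[(a)] $\big\|\int_s^t\Upsilon\,dZ_j\big\|_{L^p}\leq C(t-s)^{1/2}\sup_{r\in[s,t]}\|\Upsilon(r)\|_{L^p}$;
\item[(b)] $\|S_I(s,t)\|_{L^p}+\|\widehat S_I(s,t)\|_{L^p}\leq C(t-s)^{\|I\|/2}$;
\item[(c)] $\|S_I(s,t)-\widehat S_I(s,t)\|_{L^2}\leq C(t-s)^{(\|I\|+\theta)/2}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (a) follows from the inequalities of Burkholder--Davis--Gundy and Minkowski, since $\beta$ and $\sigma$ are bounded. It also holds for the frozen process. Part (b) follows from (a) and \eqref{ITO} by induction on $\|I\|$.

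For (c), put $D_I(r)=S_I(s,r)-\widehat S_I(s,r)$, so that $D_\emptyset=0$. Since $\sigma$ is bounded, (A) implies
\[
 \|\sigma(r)-\sigma(s)\|_{L^4}+\|Q(r)-Q(s)\|_{L^4}\leq C(r-s)^{\theta/2}.
\]
By \eqref{ITO}, $dD_{I0}=D_I\,dr$, and for $j\geq1$,
\begin{align*}
 dD_{Ij}&=D_I\,dZ_j+\widehat S_I\Big(\beta_j\,dr+\sum_{l=1}^m\big(\sigma_{jl}(r)-\sigma_{jl}(s)\big)dW_l\Big)\\
 &\quad+\frac12\Big(Q_{ij}(r)D_J+\big(Q_{ij}(r)-Q_{ij}(s)\big)\widehat S_J\Big)dr.
\end{align*}
The second line is present only if $I=Ji$ with $i\geq1$. Assume that (c) holds for words of smaller weight. Then the integral of $dD_{I0}$ has the required bound. In the formula for $dD_{Ij}$, use (a), H\"older's inequality and (b) with $p=4$. The term containing $\beta_j$ contributes at most $C(t-s)^{\|I\|/2+1}$ in $L^2$, and every other term contributes at most $C(t-s)^{(\|I\|+1+\theta)/2}$. Since $\theta\leq1$, this completes the induction.
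\end{proof}

\end{document}
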